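# Infinitely many non-hyperbolic strange attractors at every parameter of locally generic $C^\infty$ families

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every closed manifold of dimension at least three we construct an open set of $k$-parameter families of diffeomorphisms in which a generic family has, at *every* parameter, infinitely many non-hyperbolic strange attractors, each of them $C^1$-robust. This holds for $C^d$ families of $C^r$ diffeomorphisms whenever $1\le d\le r\le\infty$ and $r\ge2$. Barrientos and Rojas had obtained infinitely many non-hyperbolic strange attractors at almost every parameter, for $3\le d<r-1$. To our knowledge the case $d=\infty$ is new even for sinks.

## 1. Introduction

Let $M$ be a closed manifold of dimension $m$, and let $\mathbb I=[-1,1]^k$. For $1\le d\le r\le\infty$, let $C^{d,r}$ be the space of families $f=(f_a)_{a\in\mathbb I}$ of diffeomorphisms of $M$ with continuous derivatives $\partial_a^i\partial_z^jf_a(z)$ for $i\le d$ and $i+j\le r$. It carries the topology of uniform convergence of each of these derivatives. It is a Baire space in which smooth ($C^\infty$) families are dense.

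As in [BRo], a *strange attractor* of $g$ is a compact invariant set whose stable set has non-empty interior, and which contains a point $z$ with dense orbit and $\|Dg^n(z)\|\ge e^{cn}$ for all $n\ge0$ and some $c>0$. We call a non-hyperbolic strange attractor *robust* if it equals $\bigcap_n g^n(V)$ for a compact set $V$ with $g(V)\subset\operatorname{int}V$, and $\bigcap_n\tilde g^n(V)$ is a non-hyperbolic strange attractor for every $\tilde g$ that is $C^1$-close to $g$.

An open subset of $C^{d,r}$ is a *sectionally dissipative Berger domain* if the following holds for a dense set of its families. The cube $\mathbb I$ is covered by open balls over each of which a homoclinic tangency persists, with $C^d$ dependence on $a$, at a saddle for which the product of any two multipliers has modulus less than one.

### Known results

Colli [C] and Leal [L] proved that infinitely many Hénon-like strange attractors coexist for a dense set of maps in sectionally dissipative Newhouse domains. Colli asked whether infinitely many strange attractors can coexist for a positive-measure set of parameters in typical families. The best results we know in this direction are the following.

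* **Barrientos–Rojas** [BRo]. If $m\ge3$ and $3\le d<r-1$, a generic family in a sectionally dissipative Berger domain has infinitely many non-hyperbolic (Hénon-like) strange attractors at Lebesgue almost every parameter.
* **Berger** [B1, B2]. For $m\ge3$ and $d<\infty$, there are open sets of families in which a generic family has infinitely many sinks at every parameter. Barrientos and Raibekas [BRa2] proved an analogue for attracting circles, for $d<r-1$.
* **Mints–Turaev** [MT]. Among $C^\infty$ families meeting a sectionally dissipative Newhouse domain, those with infinitely many sinks on some open set of parameters are dense. This is a density statement, not a genericity statement.

### New results

**Theorem A.** *Let $m\ge3$, $k\ge1$, $1\le d\le r\le\infty$ and $r\ge2$. There are a non-empty open set $\mathcal U\subset C^{d,r}$ and a residual set $\mathcal R\subset\mathcal U$ with the following property. For every $f\in\mathcal R$ and **every** $a\in\mathbb I$, the map $f_a$ has infinitely many pairwise disjoint robust non-hyperbolic strange attractors, infinitely many sinks and infinitely many sources.*

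*The set $\mathcal U$ is a sectionally dissipative Berger domain. For $d\ge2$ it is the intersection of $C^{d,r}$ with one $C^2$-open set, independent of $d$ and $r$.*

Compared with [BRo], there are no exceptional parameters, the attractors are robust, and the restriction $3\le d<r-1$ is removed. In particular, finiteness of attractors is not Kolmogorov typical for $C^\infty$ families, a case not covered by [B1, B2].

The conclusion is proved in the Berger domain that we construct; we do not claim it in every Berger domain. Our attractors are partially hyperbolic rather than Hénon-like. When $3\le d<r-1$, the theorem of [BRo] also applies to $\mathcal U$. Surfaces are not treated.

Theorem A is deduced from a universality statement. Let $\mathbb B_s=[-s,s]^m$.

**Theorem B.** *The set $\mathcal R$ can be chosen so that the following holds for all $f\in\mathcal R$ and $a\in\mathbb I$. For every smooth diffeomorphism $\Phi$ of $\mathbb R^m$ with constant positive Jacobian and every $s\in\mathbb N$, there are $p\ge s$ and a smooth embedding $\psi:\mathbb R^m\to M$ such that the sets $f_a^j(\psi(\mathbb B_s))$, $0\le j<p$, are pairwise disjoint and*
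$$\|\psi^{-1}\circ f_a^p\circ\psi-\Phi\|_{C^{\min(s,r)}(\mathbb B_s)}<1/s .$$

When this conclusion holds we say that $f_a$ *realizes* $(\Phi,s)$. This is an open condition on $f_a$.

Without parameters, generic universal dynamics was obtained in the $C^1$ topology by Bonatti and Díaz [BD2], and in the $C^r$ topology on surfaces by Turaev [Tu]. Mints and Turaev [MT] obtained it in higher dimensions for one- and two-dimensional target maps. Those results do not require constant Jacobian. Theorem B has targets of full dimension and holds at every parameter.

### Method

We use the blenders of Bonatti and Díaz [BD1], Berger's idea of using a blender on parameter jets to make a connection persist [B1, B2], lifts to bundles of tangent planes as in [BRa1], and rescaling in the spirit of [GST, Tu]. There are two new ingredients.

1. A parablender as in [B1, B2] controls jets of a fixed order. In §3 we show that one $C^2$-open condition controls jets of *all* orders. Along almost neutral orbits, the higher jets follow a controllable linear system determined by the 2-jet of the family.
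2. In §4 we realize arbitrary compositions of affine maps and a quadratic shear as limits of rescaled return maps. The perturbations needed are exponentially small, so they can be localized to polynomially small parameter cubes.

Standard invariant manifold theory [HPS] is used freely.

## 2. The open set

### 2.1 The model

Write $z=(x,t,y)\in\mathbb R\times\mathbb R\times\mathbb R^{m-2}$. Superscripts $x,t,y$ denote components, and $\mathbf e_1,\dots,\mathbf e_m$ is the standard basis. Norms are sup norms unless stated otherwise.

A *letter* is a tuple $i=(\lambda,\beta_0,\beta,\omega,q)$. Here $\lambda\in\{5/6,6/5\}$, $\beta_0=\pm1$, $\beta,\omega\in\{\pm1\}^k$, and $q$ is a quadratic form on $\mathbb R^k$ whose monomial coefficients are all $\pm1$. Fix $\delta>0$, small in terms of $k$, and put
$$g_i(t,a)=(\lambda+\delta^4\,\omega\cdot a)\,t+\delta\beta_0+\delta^2\,\beta\cdot a+\delta^3q(a).$$

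Add two more indices $P,Q$. For all indices choose distinct $x_i\in(-\frac12,\frac12)$ and distinct $y_i\in(-\frac12,\frac12)^{m-2}$, with $x_P=0$ and $y_P=0$. Choose a diagonal matrix $\mathsf M$ with small, strictly decreasing positive entries, and then a large number $L$. Set
$$g_Q=\tfrac65t,\qquad g_P=L^{-2}t,\qquad \mathsf M_P=L^{-2}\mathsf M,\qquad \mathsf M_i=\mathsf M\quad(i\ne P).$$
Near the box $R_i=\{|x-x_i|\le2/L,\ |t|\le2,\ |y|\le2\}$ define
$$F_a(x,t,y)=\big(L(x-x_i),\ g_i(t,a),\ y_i+\mathsf M_iy\big).$$
The boxes are pairwise disjoint, and their images have disjoint $y$-projections. We also write $P,Q$ for the fixed points in $R_P,R_Q$.

For $1\le j<m$ choose distinct points $p_j\in W^u_{loc}(Q)$ with $1<x<2$, and distinct points $p_j'\in W^s_{loc}(P)$ with $1<|y|<2$. For small $h$ define
$$F_a(p_j+h)=p_j'+J_jh+h_jh_{\min(j,2)}\mathbf e_j, \tag{2.1}$$
where $J_j$ is the rotation by $\pi/2$ in the $(\mathbf e_j,\mathbf e_{j+1})$-plane.

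We have defined orientation-preserving embeddings of finitely many disjoint balls, with disjoint images. By the disc theorem and isotopy extension, they extend to a smooth family of compactly supported diffeomorphisms of $\mathbb R^m$. Place
$$K=3k+1$$
*copies* of this family in disjoint charts of $M$, and extend by the identity.

Let $\mathcal U$ be the set of families in $C^{d,r}$ that are $\eta$-close to this model in $C^{\min(d,2),2}$. **All smallness requirements on $\eta$ will depend only on the model.** A smooth family in $\mathcal U$ is tacitly extended to a slightly larger parameter cube. Until §5 we work in one copy.

For $O\in\{P,Q\}$, let $\chi_1^O(a)>\dots>\chi_m^O(a)$ be the logarithms of the eigenvalues at the continuation of $O$. For large $L$ and small $\eta$,
$$\chi_1^P>0>\chi_1^P+\chi_2^P,\qquad \chi_2^Q>0>\chi_3^Q,\qquad \sum_l\chi_l^P<0<\sum_l\chi_l^Q. \tag{2.2}$$
Thus $\dim W^u(P)=1$, $\dim W^u(Q)=2$, and $P$ is sectionally dissipative.

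Call $R_Q$ and the boxes with $\lambda=6/5$ *expanding*. Their maximal invariant set is a horseshoe $\mathcal H\ni Q$, conjugate to a full shift, with two-dimensional unstable bundle.

### 2.2 Connections

Lift $f_a$ to the bundle of complete flags. At $O\in\{P,Q\}$, let $E_j^-$ be the sum of the first $j$ eigenlines. This flag is a hyperbolic fixed point of the lift, attracting within its fibre. Its unstable manifold is therefore the graph of an invariant flag field $(E_j^-)$ along $W^u(O)$.

In the same way, the sums $E_j^+$ of the last $m-j$ eigenlines extend along $W^s(O)$. Compact pieces of these fields depend continuously, in the $C^1$ topology, on $f_a$ in the $C^2$ topology. They are smooth in $(a,z)$ when $f$ is smooth.

We use two kinds of heteroclinic orbits.

* A *connection of type $0$* is an orbit from $P$ to $Q$ along which $E_l^-$ and $E_l^+$ are complementary for all $l$.
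* A *connection of type $j$*, for $1\le j<m$, is an orbit from $Q$ to $P$ along which $E_l^-$ and $E_l^+$ are complementary exactly when $l\ne j$. We also require that $W^u(Q)$ and $W^s(P)$ meet transversally there, and that $\det(E_j^-,E_j^+)$ have a simple zero along their curve of intersection.

Near the boxes, $Df_a$ is close to a diagonal matrix with strictly decreasing positive entries. Hence it preserves a thin cone around $\langle\mathbf e_1,\dots,\mathbf e_l\rangle$, and its inverse preserves a thin cone around $\langle\mathbf e_{l+1},\dots,\mathbf e_m\rangle$. Consequently:

$(*)$ Along a homoclinic or heteroclinic orbit that stays near the boxes, $E_l^-$ and $E_l^+$ are complementary for all $l$.

**Lemma 2.1.** *Let $f\in\mathcal U$ be smooth. For every $a_0$ and every $1\le j<m$, the map $f_{a_0}$ has infinitely many connections of type $j$. Each continues smoothly to nearby parameters.*

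*Proof.* In the model, the flags along the local invariant manifolds are the coordinate flags. So $\det(E_l^-,E_l^+)$ is, up to sign, the $l$-th leading principal minor of the derivative of (2.1).

For $j=1$ the intersection curve is $h_2=h_1^2$, and the first minor is $2h_1$. For $j\ge2$ the curve is the $h_2$-axis, and the $j$-th minor is $2h_2$ or $h_2$. The other minors equal $1$ at $h=0$. Thus $p_j$ lies on a connection of type $j$. By the implicit function theorem it persists under $C^1$-small changes of the lifted invariant manifolds.

By $(*)$, a homoclinic orbit of $Q$ in $\mathcal H$ lifts to a transverse homoclinic orbit of $(Q,E^-)$. The inclination lemma gives infinitely many disjoint discs of the lifted unstable manifold that converge in $C^1$ to the local one. Each sufficiently close disc contains a connection of type $j$ near $p_j$. These orbits are distinct, because after passing near $p_j$ they remain in $R_P$. ∎

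For a closed parameter cube $B$ of side $\rho$, let $B'$ be the set of its points at distance at least $\rho/(4K)$ from $\partial B$. Put
$$\Gamma_a=W^u_{loc}(P_a)\cap\bigcup_{i\text{ a letter}}R_i .$$
A *perturbation* means post-composition with a family of diffeomorphisms. Its support is the support of that family.

## 3. Persistent connections in every regularity

**Proposition 3.1.** *Let $f\in\mathcal U$ be smooth. Fix integers $1\le d'\le d$, $s\ge d'$ and $N_1\ge1$, and fix $\varepsilon>0$. For every sufficiently small $\rho$ and every cube $B$ of side $\rho$ meeting $\mathbb I$, there is a smooth perturbation of $f$ with the following properties.*

1. *Its $C^{d',s}$ size is $O(\rho)$, uniformly in $B$.*
2. *It is supported over $\operatorname{int}B$, in the $\varepsilon$-neighbourhood of $\Gamma_a$.*
3. *The perturbed family has $N_1$ distinct connections of type $0$, depending smoothly on $a\in B'$.*

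Let $a_0$ be the centre of $B$, and write $b=a-a_0$. Constants in the proof may depend on the data of the proposition, but not on $a_0$, $\rho$ or the time $j$.

Let $n\ge\max(d',100)$ be an integer, to be fixed at the end of Step 3, and put $\sigma=2^{1/n}$. Constants in Steps 1–3 are independent of $n$.

Write $W^u_{loc}(P_a)$ as a graph $(t,y)=\gamma(x,a)$, and let $h_a(x,t,y)=(x,(t,y)+\gamma(x,a))$. For small $\eta$, the family $h$ is close to the identity in $C^{\min(d,2),2}$. Set $f^{(0)}=f\circ h$ and $f^{(j)}=f$ for $j\ge1$. In these coordinates the unstable manifold at time $0$ is the $x$-axis.

### Step 1. Controlling the 1-jet and a centre vector

For $v\in(\mathbb R^m)^k$ and $e\in\mathbb R^m$, consider at $a=a_0$ the lifted maps
$$(z,v,e)\mapsto\big(f^{(j)}(z),\ Df^{(j)}(z)v+\partial_af^{(j)}(z),\ \sigma^{-1}Df^{(j)}(z)e\big).$$
Group the coordinates as $X=(x,v^x,e^x)$, $T=(t,v^t,e^t)$ and $Y=(y,v^y,e^y)$.

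A *disc* is the graph of a $\delta^3$-Lipschitz map $X\mapsto(T,Y)$, defined on $|X|\le1$, such that
$$|Y|\le1,\qquad |t|\le2\delta,\qquad |v^t|\le2\delta^2,\qquad \tfrac12\le e^t\le2 .$$

Given a disc and an arbitrary pair $(\omega,q)$, complete the pair to a letter by looking at the point $X=0$ of the disc. Choose $\beta_0$ and the entries of $\beta$ with signs opposite to those of $t$ and $v^t$, arbitrarily where these vanish. Choose $\lambda=5/6$ if $e^t\ge1$, and $\lambda=6/5$ otherwise.

Over the box of this letter, the model lift is a product in $(X,T,Y)$. It expands $X$ by at least $L/2$ and strongly contracts $Y$. On $T$ it is $2$-Lipschitz, and acts by
$$t\mapsto\lambda t+\delta\beta_0+O(\delta^2),\qquad v^t\mapsto\lambda v^t+\delta^2\beta+O(\delta^3),\qquad e^t\mapsto\sigma^{-1}\lambda e^t+O(\delta^4).$$
The new values satisfy $|t|\le1.5\delta$, $|v^t|\le1.5\delta^2$ and $0.55\le e^t\le1.7$.

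The actual lift is $C^1$-close to the model lift. Hence the image of the part of the disc over this box contains a new disc, and the inverse map between the two discs contracts by at least a factor $2$.

Start from the disc $T=(0,0,1)$, $Y=0$. Every sequence $(\omega_j,q_j)_{j\ge0}$, which we call a *control*, now determines a sequence of discs and a unique orbit $(z_j,v_j,e_j)$ through them.

Call a control-dependent sequence *causal* if it is uniformly bounded, and if changing the control only at times $\ge J$ changes its $j$-th term by $O(\theta_j)$, uniformly in $J$, where
$$\theta_j=\min(1,2^{j-J}).$$
By the backward contraction, $(z_j,v_j,e_j)$ is causal.

If $d'=1$, fix $n$, put $\hat z_j(b)=z_j+v_jb$, and go to Step 4. In Steps 2 and 3 we assume $d'\ge2$, so that $f$ is jointly $C^2$-close to the model.

### Step 2. Reduction to a scalar recursion

We construct polynomials of degree at most $d'$ in $(b,w)\in\mathbb R^k\times\mathbb R$,
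$$Z_j(b,w)=z_j+v_jb+e_jw+\cdots\in\mathbb R^m,\qquad G_j(b,w)=\sigma w+\cdots\in\mathbb R,$$
where the dots denote terms of degree at least two. Their coefficients will be causal, and they will satisfy
$$f^{(j)}_{a_0+b}(Z_j(b,w))\equiv Z_{j+1}(b,G_j(b,w))\quad\text{modulo terms of degree}>d'. \tag{3.1}$$
We require the nonlinear terms of $Z_j$ to have zero $t$-component, and those of $Z_0$ to have zero $y$-component as well.

Equation (3.1) holds in degrees $0$ and $1$. Proceed by induction on the degree, and put $A_j=Df^{(j)}_{a_0}(z_j)$. The coefficients $\mathsf z_j,\mathsf g_j$ of a monomial $b^\alpha w^l$ must solve
$$\sigma^l\mathsf z_{j+1}+\mathsf g_je_{j+1}-A_j\mathsf z_j=\mathsf r_j,\qquad \mathsf z_j^t=0,\qquad \mathsf z_0^y=0. \tag{3.2}$$
Here $\mathsf r_j$ is a polynomial in the derivatives of $f^{(j)}$ at $(a_0,z_j)$ and in coefficients of lower degree at times $j$ and $j+1$. It is therefore causal.

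First replace $A_j$ by the diagonal model matrix. The $t$-row of (3.2) gives $\mathsf g_j=\mathsf r_j^t/e_{j+1}^t$. The $x$-row is then solved backwards and the $y$-row forwards, by geometric series. Since $1\le\sigma^l\le2$ and $1\le\theta_{j+1}/\theta_j\le2$, the solution operator has norm bounded in terms of the model alone, both for the sup norm and for the norm $\sup_j|\cdot|/\theta_j$.

For small $\eta$, a Neumann series gives the same conclusion for the actual $A_j$. The sup-norm bound gives a bounded solution. The weighted bound, applied to the difference of the equations for two controls, shows that it is causal. This completes the induction.

In degree two, $\mathsf r_j$ and hence $\mathsf z_j$ are bounded in terms of the model alone. The $t$-row of (3.2) then shows that, up to an error tending to zero with $\eta$, the quadratic part of $e_{j+1}^tG_j$ is
$$\delta^3q_j(b)+\delta^4(\omega_j\cdot b)(v_j^t\cdot b+e_j^tw).$$
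Thus
$$G_j(b,w)=\sigma(1+\bar\omega_j\cdot b)\,w+\bar q_j(b)+(\text{a multiple of }w^2)+(\text{terms of degree}\ge3). \tag{3.3}$$
The coefficients of $\bar\omega_j$ and $\bar q_j$ have *the signs prescribed by the control* $(\omega_j,q_j)$. Their moduli lie in $[c,1]$, where $c=\delta^4/10$.

### Step 3. Controlling all higher jets

Let $\mathcal A$ be the algebra of polynomials in $b$ modulo terms of degree $>d'$, normed by the sum of the moduli of the coefficients. Let $\mathcal J$ be the ideal of elements without terms of degree $0$ or $1$. Define $U_j\in\mathcal J$ by
$$U_0=0,\qquad U_{j+1}=G_j(b,U_j).$$

**Claim.** *Fix $j_0$. If $n$ is large, every choice of the first $j_0$ terms of the control extends to a control for which $(U_j)$ is bounded, uniformly in $a_0$.*

*Rescaling.* Put $u_j(b)=n^{3/2}U_j(b/n)$. A monomial $b^\alpha w^l$ of $G_j$ acquires the factor $n^{3/2-|\alpha|-3l/2}$. So on any fixed ball of $\mathcal J$, (3.3) becomes
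$$u_{j+1}=\sigma\Big(1+\frac{\bar\omega_j\cdot b}{n}\Big)u_j+n^{-1/2}\bar q_j+O(n^{-3/2}). \tag{3.4}$$
On that ball the map $u_j\mapsto u_{j+1}$ has Lipschitz constant $1+O(1/n)$. It changes by $O(n^{-1/2}\theta_j)$ when the control is changed at times $\ge J$.

*The limiting system.* Choose a smooth path $W:[0,1]\to\mathbb R^k$ with $W(0)=0$ and $|W'|\le c/2$, on which no nonzero polynomial of degree at most $d'$ vanishes identically. A small multiple of $(\tau,\tau^{d'+1},\tau^{(d'+1)^2},\dots)$ will do. Put
$$E(\tau)=2^\tau\exp(W(\tau)\cdot b)\in\mathcal A .$$

For smooth paths $V$ of quadratic forms with $V(0)=0$, consider the linear map
$$V\longmapsto\int_0^1E^{-1}V'\,d\tau\in\mathcal J .$$
This map is onto. Indeed, suppose a linear functional $\phi$ annihilates its image. Then $\phi(e^{-W(\tau)\cdot b}q)=0$ for every $\tau$ and every quadratic form $q$. This expression is a polynomial in $W$ of degree at most $d'$, so it vanishes for all $W\in\mathbb R^k$. Hence $\phi(b^\alpha q)=0$ for all $\alpha$ and $q$, and $\phi=0$.

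Choose a linear map $u\mapsto V_u$ with $\int_0^1E^{-1}V_u'\,d\tau=-u$, and put
$$R=1+\sup_{\|u\|\le1,\ 0\le\tau\le1}\Big\|E(\tau)\Big(u+\int_0^\tau E^{-1}V_u'\Big)\Big\| .$$

*Induction over blocks of length $n$.* Let $J$ be a multiple of $n$. Suppose the control has been chosen before time $J$ so that, for every continuation,
$$\|u_j\|\le R\quad(j\le J),\qquad \|u_J\|\le1 .$$
This holds for $J=0$. By the estimates following (3.4), the values of $u_J$ for two continuations differ by at most
$$O(n^{-1/2})\sum_{j<J}(3/2)^{J-j}2^{j-J}=O(n^{-1/2}).$$
Let $u$ be one of these values.

We choose the next $n$ terms of the control so that, for every continuation and every $0\le l\le n$,
$$\sum_{j=J}^{J+l-1}\bar\omega_j=nW(l/n)+O(1),\qquad \sum_{j=J}^{J+l-1}\bar q_j=n^{1/2}V_u(l/n)+O(1). \tag{3.5}$$
This is done one term at a time. Once the control is known before time $J+l$, causality determines the two sums up to a constant $C_1$. Evaluate the errors in (3.5) for one continuation. Choose each sign in $(\omega_{J+l},q_{J+l})$ opposite to the sign of the corresponding error.

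For large $n$, the increments of the targets $nW(l/n)$ and $n^{1/2}V_u(l/n)$ have components of modulus at most $c/2$. So whenever a component of the true error exceeds $C_1$ in modulus, its next increment has the opposite sign. All increments have modulus at most $2$. The errors therefore never exceed $C_1+2$. Prescribing the first $j_0$ terms adds at most $2j_0$. This proves (3.5).

Taking logarithms in $\mathcal A$ and using the first relation in (3.5) gives
$$\Pi_l:=\prod_{j=J}^{J+l-1}\sigma\Big(1+\frac{\bar\omega_j\cdot b}{n}\Big)=E(l/n)+O(1/n).$$
As long as the preceding terms have norm at most $R$, (3.4) gives
$$u_{J+l}=\Pi_l\Big(u_J+n^{-1/2}\sum_{i<l}\Pi_{i+1}^{-1}\bar q_{J+i}\Big)+O(n^{-1/2}).$$
Replace $\Pi_{i+1}$ by $E((i+1)/n)$, at a total cost $O(n^{-1/2})$, and sum by parts using the second relation in (3.5). The result is
$$u_{J+l}=E(l/n)\Big(u+\int_0^{l/n}E^{-1}V_u'\,d\tau\Big)+O(n^{-1/2}).$$

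For large $n$, induction on $l$ shows that $\|u_{J+l}\|\le R$ throughout the block. At its end the main term vanishes, so $\|u_{J+n}\|=O(n^{-1/2})\le1$. This proves the Claim.

Fix such an $n$ and such a control. Let $\hat z_j(b)$ be $Z_j(b,U_j(b))$ truncated at degree $d'$.

### Step 4. From jets to connections

The polynomials $\hat z_j$ have uniformly bounded coefficients, and $\hat z_0$ takes values in the $x$-axis. Put
$$p(a)=h_a(\hat z_0(a-a_0))\in W^u_{loc}(P_a),$$
and from now on write $z_0$ for $p(a_0)$. The sequence $p(a),\hat z_1(b),\hat z_2(b),\dots$ is $O(|b|)$-close to the orbit $(z_j)$. By (3.1), or by Step 1 if $d'=1$, it is a pseudo-orbit of $f_a$ with jumps $O(|b|^{d'+1})$, uniformly in $j$.

The orbit $(z_j)$ has an exponential dichotomy with uniform constants. Its unstable plane is spanned by the strongly expanded tangent to $W^u(P)$ and by $e_j$, which satisfies $A_je_j=\sigma e_{j+1}$. Its stable space lies in a thin cone around the $y$-space. Consequently the operator
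$$(\xi_j)_j\longmapsto\big((\xi_{j+1}-Df_{a_0}(z_j)\xi_j)_j,\ \xi_0^y\big)$$
on bounded sequences has a uniformly bounded inverse.

Apply the implicit function theorem in $\ell^\infty$, with a small uniform radius $\varepsilon_1$. For $(a,y)$ in a uniform neighbourhood of $(a_0,z_0^y)$, there is a unique orbit of $f_a$ that stays $\varepsilon_1$-close to $(z_j)$ and whose initial point $\Xi(a,y)$ has $y$-coordinate $y$. The map $\Xi$ is smooth, with uniform bounds on the derivatives of each order. The inverse estimate, applied to our pseudo-orbit, gives
$$\Xi(a,p^y(a))-p(a)=O(|a-a_0|^{d'+1}). \tag{3.6}$$

Next we approximate $\Xi$ by pieces of $W^s(Q_a)$. Follow the same letters before a large time $J$. Then continue Step 1 for the $z$-component only, always taking $\lambda=6/5$. This gives an orbit $(z_j')$ with $z_j'-z_j=O(2^{j-J})$ for $j\le J$, which stays in the expanding boxes from time $J$ on.

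Thus $z_J'$ lies on a local stable manifold of $\mathcal H$. Move it arbitrarily slightly onto one whose itinerary ends in $QQQ\cdots$, and pull back by $f_{a_0}$. The same properties hold, and now $z_0'\in W^s(Q_{a_0})$.

These orbits have dichotomy constants independent of $J$. Before time $J$, their derivative cocycle differs from that of $(z_j)$ by a uniformly summable sequence. After time $J$, the invariant cone around the $(x,t)$-plane is uniformly expanded.

The associated maps $\Xi^J$ are therefore defined on a common neighbourhood and bounded in every $C^l$. By uniqueness, every limit of them is $\Xi$. Hence $\Xi^J\to\Xi$ in $C^\infty$. Moreover $\Xi^J(a,y)\in W^s(Q_a)$, because its orbit eventually stays in a small neighbourhood of $Q$.

By (3.6) and Taylor's formula, for $J$ large in terms of $\rho$ the function $\Delta(a)=\Xi^J(a,p^y(a))-p(a)$ satisfies
$$|\partial^\alpha\Delta|=O(\rho^{d'+1-|\alpha|})\quad\text{on }B,\qquad|\alpha|\le d'.$$
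Post-compose $f_a$ with
$$z\longmapsto z+\varphi_1(a)\,\varphi_2(z-z_0)\,\Delta(a).$$
Here $\varphi_1$ is a rescaled bump function supported in $\operatorname{int}B$ and equal to $1$ on $B'$. The bump function $\varphi_2$ equals $1$ near $0$ and has a small support, independent of $\rho$. This perturbation has $C^{d',s}$ size $O(\rho)$.

The past of $p(a)$ lies in $R_P$. The future of $p(a)+\Delta(a)$ has $y$-coordinate bounded away from zero. So neither meets the support. For $a\in B'$ we obtain an orbit from $P$ to $Q$, which has type $0$ by $(*)$.

Finally, choose $j_0$ so that there are $N_1$ different initial control words of length $j_0$, and carry out the construction for each of them. The resulting points $z_0$ have different itineraries up to time $j_0$, so they are uniformly separated. The $N_1$ perturbations can therefore be given disjoint supports. ∎

## 4. Renormalization

### 4.1 Two lemmas on groups of maps

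Let $S_c(\xi)=\xi+c\,\xi_1^2\mathbf e_2$ and $S=S_1$. For $c\ne0$, the map $S_c$ is conjugate to $S$ by $\operatorname{diag}(1,c,c^{-1},1,\dots,1)$. In particular this holds for $S^{-1}=S_{-1}$. Hence the maps
$$A_N\circ S\circ A_{N-1}\circ\cdots\circ S\circ A_0\qquad(N\ge1,\ A_l\text{ affine of determinant }1)$$
form a group $\mathcal G$, which contains all affine maps of determinant $1$.

The next lemma combines known arguments of Derksen (see [E]) and Andersén [A].

**Lemma 4.1.** *The group $\mathcal G$ is dense among smooth diffeomorphisms of $\mathbb R^m$ with Jacobian $1$, for $C^\infty$ convergence on compact sets.*

*Proof.* A *shear of degree $j$* is a map $\xi\mapsto\xi+\lambda(\xi)^jv$, where $\lambda\ne0$ is a linear form, $v\ne0$ and $\lambda(v)=0$. Since $m\ge3$, shears of the same degree are conjugate under $SL_m(\mathbb R)$.

The group $\mathcal G$ contains the shears of degree at most $2$. By polarization it contains $\xi\mapsto\xi+\xi_1\xi_2\mathbf e_3$. The commutator of this map with $\xi\mapsto\xi+\xi_1^j\mathbf e_2$ is a shear of degree $j+1$. So $\mathcal G$ contains all shears.

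Let $\Phi$ have Jacobian $1$. We may assume $\Phi(0)=0$ and $D\Phi(0)=\mathrm{Id}$. The isotopy $\Phi(\tau\xi)/\tau$, $0\le\tau\le1$, is generated by a time-dependent divergence-free field. By the Poincaré lemma, this field is a sum of fields $\partial_jH\,\mathbf e_i-\partial_iH\,\mathbf e_j$.

Approximate each $H$ by a polynomial on a large compact set, and expand the polynomial in powers of linear forms in $\xi$. The approximating field is a finite combination, with time-dependent coefficients, of fields $\lambda(\xi)^jv$ with $\lambda(v)=0$. The flows of these fields lie in $\mathcal G$. Their Euler products converge smoothly, on the given compact set, to the time-one map of the approximating field. ∎

**Lemma 4.2.** *There is $N_0=N_0(m)$ such that every element of $SL_m(\mathbb R)$ is a product of $N_0$ unitriangular matrices, alternately upper and lower. On each compact subset of $SL_m(\mathbb R)$ the factors can be chosen bounded.*

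*Proof.* Gaussian elimination gives such a factorization of some fixed even length. By Baire's theorem, the products of that length whose factors lie in a suitable compact set form a set with non-empty interior. Finitely many translates of it cover any given compact set. So twice that length suffices. ∎

### 4.2 The statement

Call a copy *nonresonant at $a_0$* if the $2m$ numbers $\chi_l^P(a_0),\chi_l^Q(a_0)$ are linearly independent over $\mathbb Q$.

We use Sternberg's theorem with parameters [Ta, IY]. It says that if a smooth family has a hyperbolic fixed point with nonresonant multipliers at $a_0$, then for every finite $l$ it is linearizable near that point, for $a$ near $a_0$, by charts that are jointly $C^l$ in $(a,z)$.

**Proposition 4.3.** *Let $f\in\mathcal U$ be smooth, and let the copy under consideration be nonresonant at $a_0$. Let $s\ge3$, and let*
$$\Psi=\mu\cdot A_N\circ S\circ\cdots\circ S\circ A_0,\qquad\mu>0,$$
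*be a positive multiple of an element of $\mathcal G$. There are a compact neighbourhood $\Omega$ of $a_0$, an integer $N_1$ and $\varepsilon>0$ with the following property.*

*Let $g$ be obtained from $f$ by Proposition 3.1 on a cube $B\subset\Omega$, with these $N_1$ and $\varepsilon$. For all large $n$ and every cube $C\subset B'$ of side $n^{-2}$, there is a $C^s$ perturbation of $g$, supported over $\operatorname{int}C$ and in this copy, that realizes $(\Psi,s)$ for all $a\in C'$. Its joint $C^s$ size tends to zero as $n\to\infty$, uniformly in $C$.*

The proof occupies §§4.3–4.5. We follow a small box along a cycle of connections. The logarithms of its side lengths, divided by $n$, will follow a polygon, which we design first.

### 4.3 The polygon

Associate the identity permutation with connections of type $0$, and the transposition $(j\ \,j+1)$ with connections of type $j$.

An odd *step* consists of a stay near $Q$ followed by a connection of nonzero type. An even step consists of a stay near $P$ followed by a connection of type $0$. Let $O_i$ be the saddle of step $i$. Let $\pi_0=\mathrm{id}$, and let $\pi_i$ be $\pi_{i-1}$ followed by the permutation of step $i$.

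Fix a sequence of steps of even length, called a *round*, in which the first connection has type $1$, the $\pi_i$ run through all permutations, and the last $\pi_i$ is the identity. Repeat it periodically, and put
$$\mathbf v_i(a)=\big(\chi^{O_i}_{\pi_{i-1}(l)}(a)\big)_{l=1}^m .$$

The vectors of a round include all permutations of $\chi^P$ and of $\chi^Q$. By averaging and (2.2), the convex cone they generate contains $\pm\mathbf 1$, where $\mathbf 1=(1,\dots,1)$. It therefore contains the projections to $\mathbf 1^\perp$ of the permutations of $\chi^Q$. These projections span $\mathbf 1^\perp$ and sum to zero, so the cone is $\mathbb R^m$. Applying this to $u-\sum\mathbf v_i$ shows that every $u\in\mathbb R^m$ is a combination of the vectors of one round with strictly positive coefficients.

A *polygon* is a sequence $\ell_i\in\mathbb R^m$, made of whole rounds, with $\ell_i-\ell_{i-1}=\tau_i\mathbf v_i$ and $\tau_i>0$. Put
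$$\nu(\ell)=2\max_l\ell^l-\min_l\ell^l,\qquad \ell_*=(-2,-4,-3,\dots,-3).$$
Then $\nu(\ell_*)=0$. The set $\{\nu<0\}$ is open and convex, contains $-\mathbf 1$, and consists of vectors with negative coordinates.

**Lemma 4.4.** *For $a$ near $a_0$ there is a polygon from $-\mathbf 1$ to $-\mathbf 1$, depending continuously on $a$, with the following properties.*

1. *One vertex, the peak, equals $\ell_*$, and it ends the first step of a round.*
2. *All other vertices lie in $\{\nu<0\}$.*
3. *Both before and after the peak there is a subsequence of $N_0+1$ vertices whose coordinates are alternately strictly increasing and strictly decreasing.*

*Proof.* First take $a=a_0$. Any two points of $\{\nu<0\}$ are joined by a polygon in that set. To see this, express their difference using one round, divide the times by a large integer, and repeat the round that many times.

For small $\tau>0$, (2.2) gives
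$$\nu(\ell_*-\tau\mathbf v_1)=-\tau(2\chi_1^Q-\chi_2^Q)<0,\qquad \nu(\ell_*+\tau\mathbf v_2)=\tau(2\chi_2^P-\chi_1^P)<0 .$$
Complete these two steps to a round, using much smaller times. Join both ends of this round to $-\mathbf 1$ by polygons passing through points near $-\mathbf 1$ with the orderings required in 3.

The vectors of a round span $\mathbb R^m$. So for nearby $a$ we can adjust the times of the first and last rounds continuously, keeping the peak and the endpoints fixed. The other conditions are open. ∎

Traverse this polygon $N$ times, and let $I$ be the total number of steps. Choose $\varepsilon_0>0$ so that replacing $\mu$ by any $\mu'$ with $|\log(\mu'/\mu)|<\varepsilon_0$ changes $\Psi$ by less than $1/(2s)$ in $C^s(\mathbb B_s)$. Choose $\Omega$ so small that the following hold on it.

* The polygon is defined.
* Both saddles have small orientation-preserving linearizing charts, jointly $C^{s+2}$, in which $f_a$ is $\operatorname{diag}(e^{\chi_l^O(a)})$.
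* There are distinct connections of the required types for all odd steps (Lemma 2.1).
* There are fixed integers $\kappa_1,\kappa_2$ with
$$0<\kappa_1\sum_l\chi_l^Q(a)+\kappa_2\sum_l\chi_l^P(a)<\varepsilon_0. \tag{4.1}$$

The last condition can be met because the two sums have irrational ratio at $a_0$.

Take $N_1=I/2$. The closures of the chosen connections are disjoint from $\Gamma_a$. Take $\varepsilon$ so small that the perturbation of Proposition 3.1 affects neither these connections nor the charts. Over $B'$, the family $g$ then has a different connection for each of the $I$ steps.

### 4.4 Frames and perturbations

From now on constants may depend on $g$, but not on $n$ or $C$. Indices of connections are taken modulo $I$. *Exponentially small* means $O(e^{-cn})$ for some $c>0$, together with the derivatives in $a$ up to order $s$.

On the $i$-th connection choose a point $p_i^-(a)$ in the local unstable manifold of $O_i$, and a later point $p_i^+(a)$ in the local stable manifold of $O_{i+1}$. Take both well inside the charts. Let $T_i$ be the iterate of $g_a$ taking $p_i^-$ to $p_i^+$, written in these charts.

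In the charts the flags are the coordinate flags. So the leading principal minors of $DT_i(p_i^-)$ are nonzero, except for the $j$-th when the type is $j\ge1$. This condition describes a single Bruhat cell, that is, a single orbit of the lower and upper triangular groups acting on the two sides. Therefore
$$DT_i(p_i^-)=\mathsf L_i\mathsf W_i\mathsf U_i,$$
with factors of class $C^{s+1}$ on $B'$. Here $\mathsf L_i$ is lower unitriangular, $\mathsf U_i$ is upper unitriangular, and $\mathsf W_i$ is a monomial matrix with the permutation of step $i$. Also $\det\mathsf W_i>0$.

For type $1$, the first component $T_i^1$ satisfies $\partial_1T_i^1=0\ne\partial_2T_i^1$ at $p_i^-$. The intersection curve is thus tangent to $\mathbf e_1$, and the simple-zero condition reads
$$\partial_1^2T_i^1(p_i^-)\ne0. \tag{4.2}$$

Let $a_C$ be the centre of $C$, and use the polygon at $a_C$. Choose integers $n_i=n\tau_i(a_C)+O(1)$, and define
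$$\mathsf D_i=\operatorname{diag}\big(e^{n_i\chi_l^{O_i}(a)}\big),\qquad \Sigma_0=e^{-n}\mathrm{Id},\qquad \Sigma_i=\mathsf W_i\mathsf D_i\Sigma_{i-1}\quad(1\le i\le I).$$
The $l$-th column of $\Sigma_i$ has one nonzero entry. It lies in row $\pi_i(l)$, and its modulus is comparable to $e^{n\ell_i^l}$. Since $C$ has side $n^{-2}$, this entry varies on $C$ by a factor $1+O(1/n)$.

The polygon is closed. Hence $\Upsilon=\Sigma_0^{-1}\Sigma_I$ is diagonal, has positive determinant, and is bounded with bounded inverse. By (4.1), after adding a bounded integer multiple of $(\kappa_1,\kappa_2)$ to $(n_1,n_2)$, we may assume that
$$\mu'=(\det\Upsilon(a_C))^{1/m}\quad\text{satisfies}\quad|\log(\mu'/\mu)|<\varepsilon_0. \tag{4.3}$$

In the chart of $O_i$ define two affine frames:
$$\begin{aligned}
\alpha_{i-1}(h)&=p_{i-1}^++\mathsf D_i^{-1}p_i^-+\mathsf L_{i-1}\,(\mathsf D_i^{-1}\mathsf U_i^{-1}\mathsf D_i)\,h,\\
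\alpha_i'(h)&=p_i^-+\mathsf D_ip_{i-1}^++(\mathsf D_i\mathsf L_{i-1}\mathsf D_i^{-1})\,\mathsf U_i^{-1}h .
\end{aligned}$$
They satisfy exactly
$$\mathsf D_i\,\alpha_{i-1}(h)=\alpha_i'(\mathsf D_ih). \tag{4.4}$$
Because the exponents are strictly ordered, the two matrices in parentheses are exponentially close to the identity. The vectors $\mathsf D_i^{-1}p_i^-$ and $\mathsf D_ip_{i-1}^+$ are exponentially small. Differentiating in $a$ only introduces powers of $n$.

It follows that there is an affine map $\mathsf E_i^0$, exponentially close to the identity, such that
$$\mathsf E_i^0\,\alpha_i^{-1}\,T_i\,\alpha_i'(h)=\mathsf W_ih+\mathsf N_i(h),\qquad \mathsf N_i(0)=0,\quad D\mathsf N_i(0)=0 .$$
The maps $\mathsf N_i$ are bounded in $C^{s+1}$ near $0$. For type $1$, the coefficient of $h_1^2$ in $\mathsf N_i^1$ is exponentially close to half the number in (4.2), because $\mathsf L_i$ and $\mathsf U_i$ are unitriangular.

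At each step we may also insert a bounded affine map $\hat{\mathsf E}_i$ of one of the following kinds:

* a translation;
* a map with upper unitriangular linear part, if the coordinates of $\ell_i$ strictly increase;
* a map with lower unitriangular linear part, if they strictly decrease.

In each case $\mathsf E_i=\Sigma_i(a_C)\hat{\mathsf E}_i\Sigma_i(a_C)^{-1}$ is exponentially close to the identity. Indeed, the $(l,l')$ entry is multiplied by a factor comparable to $e^{n(\ell_i^l-\ell_i^{l'})}$, and all coordinates of $\ell_i$ are negative.

Post-compose $g_a$ near $p_i^+$ with $\alpha_i\mathsf E_i\mathsf E_i^0\alpha_i^{-1}$. The points $p_i^+$ are isolated in the closure of the union of the connections. We can therefore cut off in disjoint neighbourhoods of fixed size that stay away from the other points of this closure. We also cut off in $a$ between $C'$ and $\partial C$, which costs a factor $O(n^{2s})$. The total perturbation is still exponentially small in $C^s$.

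### 4.5 The return map

Let $a\in C'$. After step $i$ use the coordinate $\xi$ given by $\alpha_i(\Sigma_i\xi)$. By (4.4), step $i$ becomes
$$\xi\longmapsto(\Sigma_i^{-1}\mathsf E_i\Sigma_i)\big(\xi+\Sigma_i^{-1}\mathsf N_i(\mathsf W_i^{-1}\Sigma_i\xi)\big), \tag{4.5}$$
and $\Sigma_i^{-1}\mathsf E_i\Sigma_i=\hat{\mathsf E}_i+O(1/n)$.

This formula does describe the perturbed orbit when $\xi$ is bounded. A passage near a saddle starts exponentially close to $p_{i-1}^+$ and ends exponentially close to $p_i^-$. Since the map is diagonal there, the whole passage stays in the chart, exponentially close to the forward orbit of $p_{i-1}^+$ or to the backward orbit of $p_i^-$. So the orbit meets the supports only at the ends of the steps.

For $2\le j\le s+1$, the $j$-th derivative of the nonlinear term in (4.5) is
$$O\Big(\exp\big(n(j\max_l\ell_i^l-\min_l\ell_i^l)\big)\Big).$$
Its value and first derivative vanish at $0$. Away from the peaks $\nu(\ell_i)<0$, so this term tends to zero in $C^s$ on bounded sets.

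At a peak, the derivatives of order at least three tend to zero. The coefficient of $\xi_l\xi_{l'}\mathbf e_{l''}$ is $O(e^{n(\ell_*^l+\ell_*^{l'}-\ell_*^{l''})})$, which tends to zero unless $(l,l',l'')=(1,1,2)$. Here $\pi_{i-1}=\mathrm{id}$ and $\pi_i=(1\ 2)$. So the remaining coefficient is comparable in modulus to the coefficient of $h_1^2$ in $\mathsf N_i^1$. By (4.2) it is bounded and bounded away from zero. It varies by $o(1)$ on $C$.

By Lemmas 4.2 and 4.4, the inserted maps can produce arbitrary affine maps $A_l'$ of determinant $1$ from any bounded set, before the first peak, between consecutive peaks, and after the last peak. In the coordinate $\alpha_0(\Sigma_0\xi)$, the return map is therefore
$$\Upsilon(a_C)\,A_N'\,S_{c_N}\cdots A_1'\,S_{c_1}\,A_0'+o(1)$$
in $C^s$ on bounded sets, uniformly in $C$ and $a\in C'$. The numbers $c_l$ and the matrix $\Upsilon$ do not depend on the inserted maps.

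Each $S_{c_l}$ is conjugate to $S$ by a bounded element of $SL_m(\mathbb R)$. Also $\Upsilon(a_C)/\mu'$ is a bounded element of $SL_m(\mathbb R)$. We can thus choose bounded $A_l'$ for which the displayed product equals $(\mu'/\mu)\Psi$. By (4.3), this is within $1/(2s)$ of $\Psi$.

Since $\Sigma_0=e^{-n}\mathrm{Id}$, replacing the rescaling chart by its affine part in the coordinates of the copy changes the return map by $o(1)$. This gives a smooth embedding $\psi$ of $\mathbb R^m$.

The return time tends to infinity with $n$. Before that time the image of $\psi(\mathbb B_s)$ does not come back near $p_0^+$, because each connection is used only once. So the intermediate images are pairwise disjoint. This proves Proposition 4.3. ∎

## 5. Covering every parameter

**Lemma 5.1.** *For a dense set of smooth $f\in\mathcal U$, at most $k$ copies are resonant at any one parameter.*

*Proof.* Perturb a smooth family near the saddles by maps that are diagonal in the eigenframes. In this way we can add an arbitrary small constant vector to the exponent vector $\chi^\iota(a)\in\mathbb R^{2m}$ of each copy $\iota$.

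Fix $k+1$ copies and a nonzero integer vector $\mathbf n_\iota$ for each. The smooth map $a\mapsto(\mathbf n_\iota\cdot\chi^\iota(a))_\iota\in\mathbb R^{k+1}$ has an image of measure zero. So for almost every choice of the added constants, it avoids $0$. There are only countably many such maps to consider. ∎

### Proof of Theorem B

Fix $\Psi$ as in Proposition 4.3 and $s\in\mathbb N$. Let $\mathcal O(\Psi,s)$ be the set of $f\in\mathcal U$ such that $f_a$ realizes $(\Psi,s)$ for all $a\in\mathbb I$. It is open, by compactness of $\mathbb I$. We prove that it is dense.

Take $f$ as in Lemma 5.1. Every neighbourhood of $f$ contains all smooth families that are sufficiently $C^{d',s'}$-close to $f$, for some finite $d'\le d$ and some finite $s'$. Increasing $s$ only strengthens realization, so we may assume $s\ge\max(s',d',3)$.

For each $a_0\in\mathbb I$, let $\Omega(a_0)$ be a neighbourhood on which Proposition 4.3 applies to all copies that are nonresonant at $a_0$. Cover $\mathbb I$ by the interiors of finitely many of these sets. Take the largest of the corresponding $N_1$ and the smallest of the corresponding $\varepsilon$.

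For a copy $\iota\in\{0,\dots,K-1\}$ and a scale $\rho$, use the grid of cubes with vertices $\rho(\mathbb Z+\iota/K)^k$. Call a cube meeting $\mathbb I$ *usable* if it lies in one of the chosen sets $\Omega(a_0)$ for which copy $\iota$ is nonresonant at $a_0$.

Choose $\rho$ small, and apply Proposition 3.1 on every usable cube $B$ of every copy. Then choose $n$ large. In each copy, apply Proposition 4.3 on every cube $C$ of its $n^{-2}$-grid that lies in some $B'$ with $B$ usable. At each of the two stages the supports are disjoint. So the total perturbation is arbitrarily small in $C^{d',s}$.

Now fix $a\in\mathbb I$. We discard copies for three reasons.

1. For small $\rho$, all $\rho$-cubes containing $a$ lie in one common $\Omega(a_0)$. Discard the copies resonant at this $a_0$. There are at most $k$.
2. Parallel walls of different $\rho$-grids are at least $\rho/K$ apart. Discard the copies having a wall at distance less than $\rho/(2K)$ from $a$. There is at most one for each coordinate, so at most $k$ in all.
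3. Do the same for the $n^{-2}$-grids. This discards at most $k$ more.

Since $K=3k+1$, some copy remains. In that copy $a\in C'$ and $C\subset B'$ for a usable cube $B$, provided $n^{-2}\le\rho/(4K)$. Hence the perturbed family realizes $(\Psi,s)$ at every $a\in\mathbb I$.

The perturbed family is $C^s$. By openness, a sufficiently $C^s$-close smooth family has the same property. This proves density.

By Lemma 4.1, there is a countable set of maps $\Psi$ that is dense among the diffeomorphisms of $\mathbb R^m$ with constant positive Jacobian. Let $\mathcal R$ be the intersection of the sets $\mathcal O(\Psi,s)$ over these $\Psi$ and all $s$. ∎

### The set $\mathcal U$ is a sectionally dissipative Berger domain

Stop the construction above after Proposition 3.1 has been applied. Over each $B'$, work in the linearizing chart of $Q$. There is a point $p^+$ of a connection of type $0$, at which $W^u(P)$ has a tangent vector with nonzero first coordinate. There is also a point $p^-$ of a connection of type $1$, at which $\mathbf e_1$ is tangent to $W^s(P)$.

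Let $\mathsf D$ be the $n$-th power of the linear map at $Q$. By a small smooth local translation, move $p^+$ to a sufficiently accurate smooth approximation of $p^++\mathsf D^{-1}p^-$. After $n$ iterates, this point and the tangent line of $W^u(P)$ are exponentially close to $(p^-,\mathbb R\mathbf e_1)$, together with their parameter derivatives up to order $s$.

Viewed in $M$, both of these pairs depend smoothly on $a$. A second small smooth perturbation, affine near $p^-$, makes them coincide. Cut off both perturbations inside $B'$.

We obtain a homoclinic tangency of $P_a$ that depends smoothly on $a$, for all $a\in B$ at distance more than $\rho/(3K)$ from $\partial B$. By items 1 and 2 above, these open cubes cover $\mathbb I$. By (2.2), $P_a$ is sectionally dissipative. ∎

## 6. A robust attractor with constant Jacobian

It remains to construct a suitable target $\Phi$. We use a solenoid containing a blender, in the spirit of [BD1].

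**Proposition 6.1.** *There are a smooth diffeomorphism $\Phi$ of $\mathbb R^m$ with constant positive Jacobian and a compact set $V$ with $\Phi(V)\subset\operatorname{int}V$, such that the following holds for every $G$ that is $C^1$-close to $\Phi$ on $V$. The set $\Lambda_G=\bigcap_nG^n(V)$ is connected and transitive, and contains hyperbolic fixed points of unstable dimensions $1$ and $2$. At each of its points some tangent vector grows at least like $3^n$.*

*Proof.* We first construct the map for $m=3$.

**An unknotted solenoid.** Let $V=(\mathbb R/\mathbb Z)\times[-1,1]^2$, with coordinates $(\theta,t,y)$. Put $w=t+iy$ and $w'=e^{-2\pi i\theta}w$. Embed $V$ in $\mathbb R^3$ by cylindrical coordinates, with angle $2\pi\theta$, squared radius $3+\operatorname{Re}w'$ and height $\operatorname{Im}w'$. This embedding has constant Jacobian.

Normalize linking numbers so that the curve $w'=e^{2\pi il\theta}$ links the core $l$ times. The framing $w=\text{const}$ then has linking number $-1$. For small $\epsilon$, consider the embedding
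$$H_0(\theta,w)=(4\theta,\ \beta(\theta)+\epsilon w),\qquad \beta(\theta)=\tfrac14e^{10\pi i\theta}.$$
The image point has $w'=\frac14e^{2\pi i\theta}+\epsilon e^{-8\pi i\theta}w$.

The image of the core is thus a $(4,1)$ torus knot, which is unknotted. Its framing $e^{2\pi i\theta}$, normal to the torus, has linking number $4$. So the image framing $e^{-8\pi i\theta}$ has linking number $4-5=-1$. The two framed knots agree, and $H_0$ is isotopic in $\mathbb R^3$ to the inclusion.

**Adding a blender and a second saddle.** Put
$$\Theta=[-0.1,0.8],\qquad \Theta'=[-0.13,0.83],\qquad \Theta_j=\frac{\Theta+j}4,\qquad \Theta_j'=\frac{\Theta'+j}4 .$$
Deform $\beta=(\beta_1,\beta_2)$ through closed four-strand braids in $(-\frac12,\frac12)^2$, so that $\beta=(0,y_j)$ on $\Theta_j'$, for four distinct constants $y_0,\dots,y_3$. Take $\epsilon$ small enough for the whole deformation.

Let $g^0(t)=0.7t-0.2$ and $g^1(t)=0.7t+0.2$. Choose a smooth $g^2$ such that
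$$g^2(0)=0,\qquad (g^2)'(0)=1.1,\qquad 0<(g^2)'\le1.1,\qquad (g^2)'(t)\le0.7\ \text{ for }|t|\ge\tfrac14 .$$
Outside $\Theta_0'\cup\Theta_1'\cup\Theta_2'$ put $g_\theta(t)=\beta_1(\theta)+\epsilon t$. On $\Theta_j'$, for $j=0,1,2$, interpolate convexly between $\epsilon t$ and $g^j$, with $g_\theta=g^j$ for $\theta$ near $\Theta_j$. For very small $\epsilon'$ define
$$H(\theta,t,y)=\Big(4\theta,\ g_\theta(t),\ \beta_2(\theta)+\frac{\epsilon'y}{g_\theta'(t)}\Big).$$

The four strands are separated by their $y$-coordinates over $\Theta'$, and by $\beta$ elsewhere. So $H$ embeds $V$ in $\{|t|,|y|\le0.9\}$. It is isotopic to $H_0$, and its Jacobian is the constant $J=4\epsilon'$.

**Extension to $\mathbb R^m$.** By isotopy extension and a radial modification, $H$ extends from a neighbourhood of $V$ to a diffeomorphism $\tilde H$ of $\mathbb R^3$ that equals $J^{1/3}\mathrm{Id}$ near infinity.

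The volume forms $\tilde H^*\mathrm{vol}$ and $J\,\mathrm{vol}$ agree near $V$ and near infinity, and their difference has integral zero. The set $\mathbb R^3\setminus V$ is connected. Moser's theorem [Mo] therefore gives a diffeomorphism, compactly supported in $\mathbb R^3\setminus V$, that pulls the first form back to the second. Precomposing $\tilde H$ with it gives $\Phi$.

For $m>3$ take the product with $\epsilon'\mathrm{Id}$. From now on $y\in[-1,1]^{m-2}$.

**Invariant foliations.** For $\Phi$, the discs $\{\theta=\text{const}\}$ and the leaves $\{(\theta,t)=\text{const}\}$ form forward invariant foliations. The rates in the directions $y,t,\theta$ are strictly ordered.

By the graph transform, a $C^1$-close map $G$ has continuous forward invariant foliations by $C^1$ discs $D(z)$ and strongly contracted leaves $L(z)\subset D(z)$. The discs are graphs over $(t,y)$ and the leaves are graphs over $y$, all $C^1$-close to those of $\Phi$. We use leaves only through points of $V_0=\{|t|\le0.95\}\supset G(V)$. There is also an invariant cone field, transverse to the discs, in which the $\theta$-component of a vector is expanded by at least $3$.

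Measure distances in the discs by the Euclidean metric in $(t,y)$. Along the discs, $DG$ contracts by a factor $0.9$ outside
$$\mathcal N=\{\theta\in\Theta_2',\ |t|\le\tfrac14\}.$$

The map $G$ has a fixed point $p$ near $(\theta,t)=(0,-\frac23)$, of unstable dimension $1$. It has another near $(\frac23,0)$, of unstable dimension $2$. We have $D(p)\subset W^s(p)$. Every arc of $W^u(p)$ has an iterate that winds around $V$ and crosses all the discs transversally. Put $\Gamma=\overline{W^u(p)}\subset\Lambda_G$.

**Every leaf contained in $\mathcal B=\{\theta\in\Theta,\ |t|\le\frac12\}$ meets $\Gamma$.** The intervals $g^0([-\frac37,\frac37])$ and $g^1([-\frac37,\frac37])$ cover $[-\frac12,\frac12]$. Also $\Theta_0\cup\Theta_1\subset\operatorname{int}\Theta$, and this union is disjoint from $\Theta_2'$.

Hence a leaf $L\subset\mathcal B$ meets the surface $G(\{y=0\})$ at a point $G(z')$, where $z'$ is close to $(\Theta_0\cup\Theta_1)\times[-\frac37,\frac37]\times\{0\}$. Then $L(z')\subset\mathcal B$, $G(L(z'))\subset L$, and $G$ contracts all of $D(z')$.

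Repeating this $n$ times, we find a disc $D$ such that $G^n(D)$ meets $L$ and has diameter $O(0.9^n)$. Every disc meets $W^u(p)$. So $L$ meets $\Gamma$.

**The attractor equals $\Gamma$.** Let $\mathcal S$ be the set of $z\in V_0$ for which $L(z)$ meets $\Gamma$. It is closed and forward invariant, and it meets every disc. By the previous paragraph it contains $\mathcal N$.

For $z\in V_0$, let $\varrho(z)$ be the distance from $z$ to $\mathcal S$ within $D(z)$. A shortest segment from $z$ to $\mathcal S$ avoids $\mathcal N$, except possibly at its endpoint. Therefore
$$\varrho(G(z))\le0.9\,\varrho(z).$$
Since $\varrho$ is bounded, it vanishes on $\Lambda_G$.

So for $z\in\Lambda_G$ and every $n$, the leaf $L(G^{-n}z)$ meets $\Gamma$. Leaves are uniformly contracted, hence $z\in\Gamma$. Thus $\Lambda_G=\Gamma$, and this set is connected.

**Transitivity.** An open set meeting $\Lambda_G$ contains an arc of $W^u(p)$. An iterate of this arc crosses $D(p)\subset W^s(p)$ transversally. By the inclination lemma, later iterates of the arc meet any other open set that meets $W^u(p)$. So $\Lambda_G$ is transitive. The growth statement follows from the cone field. ∎

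### Proof of Theorem A

The statements about $\mathcal U$ were established in §2 and §5. Let $f\in\mathcal R$ and $a\in\mathbb I$. Apply Theorem B to the map $\Phi$ of Proposition 6.1, with $s$ large, and put $G=\psi^{-1}f_a^p\psi$. The set
$$\Lambda=\bigcup_{j=0}^{p-1}f_a^j(\psi(\Lambda_G))$$
is transitive. It is the maximal invariant set of a trapping region, obtained by slightly enlarging the disjoint sets $f_a^j(\psi(V))$ for $0<j<p$ and adding $\psi(V)$. It is not hyperbolic, since it is transitive and contains periodic points of different unstable dimensions.

Take $z\in\Lambda$ with dense forward orbit, and a vector $v$ with $|Df_a^n(z)v|\ge\text{const}\cdot e^{2cn}$ for some $c>0$. Replace $z$ by the iterate at which $e^{-cn}|Df_a^n(z)v|$ is smallest. Then $\|Df_a^n(z)\|\ge e^{cn}$ for all $n\ge0$.

So $\Lambda$ is a non-hyperbolic strange attractor. The same argument applies to every diffeomorphism $C^1$-close to $f_a$, so $\Lambda$ is robust.

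The set $\Lambda$ has exactly $p\ge s$ connected components. Letting $s\to\infty$ gives infinitely many distinct attractors, and distinct transitive attractors with trapping regions are disjoint.

Finally, Theorem B with $\Phi(\xi)=\xi/2$ and with $\Phi(\xi)=2\xi$ gives sinks and sources of arbitrarily large minimal period. ∎
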